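\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\uper}{u_{\mathrm{per}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
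\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Blow-Up Near the Line Soliton]{Finite Time Blow-Up for Small Localized Perturbations of the Line Soliton of the Focusing Cubic Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the line soliton of the focusing cubic nonlinear Schr\"odinger equation on $\R^2$ is unstable by blow-up. For every $s$, there are smooth compactly supported perturbations, arbitrarily small in $H^s(\R^2)$, which lead to a singularity in finite time. Thus the transverse instability of Zakharov and Rubenchik can end in collapse, as simulations have indicated. The perturbations are obtained from a solution which converges to the line soliton in negative time and blows up in finite positive time.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the focusing cubic nonlinear Schr\"odinger equation in the plane,
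\begin{equation}\tag{NLS}
iu_t+\Delta u-u+|u|^2u=0,\qquad u=u(t,x,y)\in\mathbb{C}.
\end{equation}
Multiplying $u$ by $e^{it}$ removes the term $-u$. We keep it so that the soliton is stationary.

We write $\norm{\cdot}_q$ for the spatial $L^q$ norm, $f_1$ and $f_2$ for the real and imaginary parts of a function $f$, and $\ip{f}{g}=\re\int f\bar g$. The space $\Sigma$ has norm $\norm{w}_\Sigma=\norm{w}_{H^1}+\norm{xw}_2$, with no weight in $y$.

\subsection{The Line Soliton}
The function $Q(x)=\sqrt2\operatorname{sech}x$ is a solution of NLS which does not depend on $y$. It satisfies $\int Q^2dx=4$ and $\int Q^4dx=\frac{16}3$. The operators
\[
\ell_+=-\partial_x^2+1-3Q^2,\qquad \ell_-=-\partial_x^2+1-Q^2
\]
have essential spectrum $[1,\infty)$ and kernels spanned by $Q'$ and $Q$ respectively, and $\ell_-\ge0$ (see \cite{We85}). By computation,
\begin{equation}\label{eq:chain}
\ell_-(x^2Q)=-2(Q+2xQ'),\qquad \ell_+(Q+2xQ')=2Q^3-4Q.
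\end{equation}

For $u=Q+w$, the equation becomes
\begin{equation}\label{eq:w}
iw_t+\Delta w-w+Q^2(2w+\bar w)+Q(2|w|^2+w^2)+|w|^2w=0.
\end{equation}
The coefficients are smooth and bounded, so the usual local theory \cite{Ca03} applies. Equation \eqref{eq:w} is locally well-posed in $H^1(\R^2)$ and in $\Sigma$. The forward lifespan $T^*$ is lower semicontinuous in the data, and membership in $H^s$, in $\Sigma$, or in the Schwartz class persists on the whole lifespan. If $T^*<\infty$, then $\norm{w(t)}_{H^1}\to\infty$ as $t\uparrow T^*$, and we say that $u$ blows up in finite positive time.

\subsection{Slice Mass and Variance}
Suppose $w$ is Schwartz. The mass and the momentum flux on a horizontal line are
\[
m(t,y)=\int|u|^2dx,\qquad \Pi(t,y)=\int\big(4|u_y|^2-|u|^4+Q^4\big)dx-m_{yy}.
\]
The variance in $x$ and the conserved energy, both relative to $Q$, are
\[
V(t)=\iint x^2(|u|^2-Q^2),\qquad E=\iint\tfrac12(|\nabla u|^2-Q'^2)-\tfrac14(|u|^4-Q^4).
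\]
The local conservation laws for mass and momentum give
\begin{equation}\label{eq:virial}
m_t=-2\partial_y\im\int\bar uu_y\,dx,\qquad m_{tt}=\Pi_{yy},\qquad V_t=4\im\iint x\bar uu_x,\qquad V_{tt}+2\int\Pi\,dy=16E.
\end{equation}

\subsection{Transverse Instability}
The soliton $Q$ is orbitally stable for the one dimensional equation \cite{CL82}. Zakharov and Rubenchik \cite{ZR74} found that in the plane it is linearly unstable to perturbations of long wavelength in $y$. Rousset and Tzvetkov, building on a method of Grenier \cite{Gr00}, proved nonlinear instability for both periodic and localized perturbations. In the localized case their result is as follows.

\begin{thm}[\cite{RT09}, {\cite[Theorem 8.2]{RT08}}]\label{thm:RT}
For every $s\ge0$ there is $c>0$ with the following property. For every $\delta>0$, some solution with $\norm{u(0)-Q}_{H^s(\R^2)}<\delta$ reaches $L^2$ distance $c$ from the orbit of $Q$, at a time of order $|\log\delta|$.
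\end{thm}

This theorem follows the solution only until it leaves a small neighborhood of $Q$. The physical expectation is that the line then breaks into filaments which collapse (see the review \cite{KP00}). Roidot and Mauser \cite{RM14} ask whether the instability of Theorem \ref{thm:RT} leads to blow-up or to dispersion. Their simulations, and those of Klein and Sparber \cite[Section 3]{KS25}, indicate blow-up. We know of no proof that a small localized perturbation of $Q$ can blow up.

\subsection{Blow-Up Criteria}
For solutions of finite mass, negative energy implies blow-up. This is due to Glassey \cite{Gl77} for finite variance. It underlies the instability by blow-up of ground states \cite{BC81,We83}. Ogawa and Tsutsumi \cite{OT91} introduced localized versions of the argument. Recently, Yang \cite{Ya26} and Liu \cite{Li26} removed all assumptions of symmetry and decay, for the three dimensional cubic equation and for the mass critical equation respectively.

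These results do not apply near $Q$. The mass is infinite, and the relative variance has no lower bound. Moreover, $Q$ has negative energy per unit length, so distant parts of the line can supply an unlimited amount of energy to a piece which is trying to collapse. There is no finite speed of propagation to prevent this.

\subsection{Main Results}

\begin{thm}\label{thm:main}
Let $s\ge1$. There is a solution $u$ of NLS, with $u-Q\in C((-\infty,T^*);H^s(\R^2)\cap\Sigma)$ and $T^*>0$ maximal, having the following properties.
\begin{itemize}
\item (Convergence) There are $C,c>0$ such that $\norm{u(t)-Q}_{H^s(\R^2)}\le Ce^{ct}$ for $t\le0$.
\item (Blow-Up) $T^*<\infty$. Moreover, for each $t_0\le0$, every solution whose initial data is sufficiently close to $u(t_0)$ in the norm of $\Sigma$ blows up in finite positive time.
\end{itemize}
\end{thm}

\begin{corollary}\label{cor:main}
For every $s\ge1$ and $\delta>0$ there is $w_0\in C_c^\infty(\R^2)$ with $\norm{w_0}_{H^s}<\delta$ such that the solution with initial data $Q+w_0$ blows up in finite positive time.
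\end{corollary}

\begin{remark}
The data which blow up contain a $\Sigma$-open set with $Q$ on its boundary. We do not claim that generic perturbations blow up, and we do not describe the singularity.
\end{remark}

In Section \ref{sec:ancient} we follow the instability far from $Q$. Modulations of large wavelength $L$ formally obey an elliptic system of gas dynamics type (see \cite{TZ87,KP00}). We use a solution of this system which is constant at $t=-\infty$ and, at $t=0$, has nearly all the mass of each period in a short segment. It lives for times of order $L$, while errors can grow at a rate of order one. We therefore correct it using a Carleman estimate, with no prescribed initial data. The estimate relies on the fact that near $x=0$ the modulation deforms the plane conformally. This yields exact solutions which are concentrated on $2N$ periods and tend to $Q$ as $|y|\to\infty$.

In Section \ref{sec:blowup} we prove that these solutions blow up when $N$ is large. We localize the virial identity by cutting the line at points which depend on the solution. The same cuts show that the disturbance spreads only a distance $o(N)$, so the rest of the line cannot supply enough energy to stop the collapse.

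\section{Solutions Converging to the Line Soliton}\label{sec:ancient}

Throughout, $L$ is large and $\e=2\pi/L$. The slow variables are $\tau=\e t\le0$ and $Y=\e y$. For a positive function $a(\tau,Y)$ we write
\[
\varphi=aQ(ax),\qquad \varphi_a=Q(ax)+axQ'(ax),\qquad \ell_+^a=-\partial_x^2+a^2-3\varphi^2,\qquad\ell_-^a=-\partial_x^2+a^2-\varphi^2.
\]
Then $\int\varphi^2dx=4a$, $\int\varphi\varphi_a\,dx=2$, and $\ell_+^a\varphi_a=-2a\varphi$.

\subsection{Long Wave Profiles}
Inserting $U=e^{iS(\tau,Y)/\e}\Psi(\tau,x,Y)$, with $S$ real, in the left side of NLS gives $e^{iS/\e}\mathcal R$, where
\[
\mathcal R=\Psi_{xx}-(1+S_\tau+S_Y^2)\Psi+|\Psi|^2\Psi+i\e(\Psi_\tau+2S_Y\Psi_Y+S_{YY}\Psi)+\e^2\Psi_{YY}.
\]
Let $\Omega$ be $\R^2$ or $\R\times(\R/L\Z)$. We call such a function $U$ on $(-\infty,0]\times\Omega$ \emph{admissible} if there is $a(\tau,Y)\ge a_0>0$ such that
\begin{equation}\label{eq:admissible}
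\begin{gathered}
S,\ a-1=O(e^\tau),\qquad 1+S_\tau+S_Y^2-a^2,\ \ a_\tau+2(aS_Y)_Y=O(\e^2e^\tau),\\
\Psi=\big(1+\tfrac i2\e S_{YY}x^2\big)\varphi+O(\e^2e^\tau\langle x\rangle^{-\infty}).
\end{gathered}
\end{equation}
The same bounds are required of all derivatives in $(\tau,x,Y)$. The constants, including $a_0$, must not depend on $\e$.

Fix $0<r<1$, and let $\Phi(z)=\frac{1+rz}{1-rz}$. Its real part is bounded below by a positive constant on the closed unit disc, and $\re\Phi(e^{iY})$ is the Poisson kernel $P_r(Y)$.

\begin{lemma}\label{lem:wkb}
For each $n\ge2$ there is an admissible $U$ on the cylinder with $\mathcal R=O(\e^ne^\tau\langle x\rangle^{-\infty})$, together with all derivatives. At $\tau=0$ it has $a=P_r$ and $a_\tau=-2P_r''$.
\end{lemma}

\begin{proof}
Step I: \emph{The Modulation Equations.} Define $z(\tau,Y)$ in the closed unit disc by
\begin{equation}\label{eq:z}
z=\exp\big(iY+2\tau\Phi(z)\big).
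\end{equation}
(For $r=1$, this equation describes free unitary Brownian motion \cite{Bi97}.) When $\tau<0$ the right side maps the closed disc into its interior. It therefore has a unique fixed point, at which its derivative has modulus less than one. When $\tau=0$ it is constant. Hence $z$ is smooth by the implicit function theorem. Since $z$ decays exponentially as $\tau\to-\infty$,
\[
\log z=2\tau+iY+O(\langle\tau\rangle e^{2\tau}),
\]
with all derivatives. Conversely, \eqref{eq:z} determines $\tau=\log|z|/(2\re\Phi(z))$ and then $Y$ as smooth functions of $z$. Thus $\log z$ is a global coordinate on the half cylinder.

Differentiating \eqref{eq:z} gives $(\partial_\tau+2i\Phi(z)\partial_Y)z=0$. Writing $\Phi(z)=a-ik$, we obtain
\[
a_\tau+2(ak)_Y=0,\qquad k_\tau+(k^2-a^2)_Y=0.
\]
So $S^0=\int_{-\infty}^\tau(a^2-k^2-1)\,d\tau$ satisfies $S^0_Y=k$. At $\tau=0$ we have $\partial_\tau\Phi(z)=z(\Phi^2)'(z)=4\sum j^2(rz)^j=-2\partial_Y^2\Phi(z)$, which gives the formula for $a_\tau$.

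Step II: \emph{Corrections.} Let $\mathcal E$ be the algebra of functions of $(\tau,Y)$ all of whose derivatives lie in $e^\tau L^2$. Let $\mathcal E_x$ be the corresponding class with values in the even Schwartz functions of $x$. We construct $S$ and $\Psi-Q$ as polynomials in $\e$ with coefficients in $\mathcal E$ and $\mathcal E_x$. Then $\mathcal R$ has coefficients in $\mathcal E_x$.

By \eqref{eq:chain}, the choice $S=S^0$, $\Psi=(1+\frac i2\e k_Yx^2)\varphi$ gives $\mathcal R=O(\e^2)$. Suppose that $\mathcal R=\e^n\mathcal R_n+O(\e^{n+1})$, and put $\mathfrak c=\im\int\varphi\mathcal R_n\,dx$. If $\mathfrak c=0$, we can solve $\ell_+^af_1+i\ell_-^af_2=\mathcal R_n$ in $\mathcal E_x$, and adding $\e^nf$ to $\Psi$ removes $\mathcal R_n$. To arrange $\mathfrak c=0$ we use the identity
\[
\im\int\bar\Psi\mathcal R\,dx=\frac\e2\big(M_\tau+2(S_YM)_Y\big)+\e^2\partial_Y\im\int\bar\Psi\Psi_Y\,dx,\qquad M=\int|\Psi|^2dx.
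\]
For $n=2$ the right side is $O(\e^3)$, so $\mathfrak c=0$ already.

For $n\ge3$, add $\e^{n-1}\phi$ to $S$ and $\e^{n-1}\alpha\varphi_a$ to $\Psi$, where $\phi$ is real and $2a\alpha=\phi_\tau+2k\phi_Y$. Since $\ell_+^a\varphi_a=-2a\varphi$, we still have $\mathcal R=O(\e^n)$. By the identity, $\mathfrak c$ changes by $2\alpha_\tau+4(k\alpha+a\phi_Y)_Y$. This is a divergence form operator applied to $\phi$, with Dirichlet form
\[
\iint a^{-1}\big|(\partial_\tau+2i\Phi(z)\partial_Y)\phi\big|^2d\tau\,dY=2\iint|\nabla_p\phi|^2\,dp,\qquad p_1+ip_2=\log z.
\]
In the coordinates $p$, the class $\mathcal E$ is $e^{p_1/2}H^\infty$. The Laplacian maps this class onto itself. To see this, extend to the whole cylinder and divide by the symbol $(\frac12+i\omega)^2-j^2$, which stays away from zero for $(\omega,j)\in\R\times\Z$. So $\phi\in\mathcal E$ can be chosen to cancel $\mathfrak c$. All corrections are $O(\e^2)$, and \eqref{eq:admissible} follows.
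\end{proof}

\subsection{A Carleman Estimate}
The linearization of NLS at $U$ is the formally symmetric operator
\[
P_Uv=iv_t+\Delta v-v+2|U|^2v+U^2\bar v.
\]
The next estimate is in the spirit of the convexity arguments of Agmon and Nirenberg \cite{AN67}. Its essential feature is that the constant is only a power of $\e$.

\begin{prop}\label{prop:carleman}
Let $U$ be admissible and $\frac12\le\lambda\le1$. For small $\e$ and all $v\in C_c^\infty((-\infty,0)\times\Omega)$,
\[
\norm{e^{(\lambda+0.1)\tau}v}_{L^2_tH^1}\le C\e^{-3}\norm{e^{\lambda\tau}P_Uv}_{L^2_tH^1}.
\]
The constant and the smallness of $\e$ depend only on the constants in \eqref{eq:admissible}.
\end{prop}

\begin{proof}
For a large constant $K$, set
\[
\kappa=e^{\tau/100},\qquad \gamma=(\lambda+\tfrac1{20})e^{100K\kappa}.
\]
Then $\gamma_t=\e K\kappa\gamma$ and $\gamma\ge\max(\frac12,50K\kappa)$. We choose $\e$ after $K$, so that $\gamma\le\e^{-1/2}$. Constants do not depend on $K$ unless this is indicated.

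Step I: \emph{A Moving Frame.} Let $\sigma=2S_{YY}$ and $q(x)=x^2\chi_0(\e^{1/4}x)$, where $\chi_0\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. Put
\[
\Theta=\frac S\e+\frac{\e\sigma q}4,\qquad X=\Big(\frac{\e\sigma q'}2,\ 2S_Y-\frac{\e^2\sigma_Yq}2\Big),\qquad D=\partial_t+X\cdot\nabla,\qquad\cD=D+\tfrac12\dv X.
\]
By \eqref{eq:admissible}, $e^{-i\Theta}U=\varphi+O(\e^2e^\tau\langle x\rangle^{-\infty})$. Writing $v=e^{i\Theta}f$, we find $e^{-i\Theta}P_Uv=i\cD f-\cH f$, with
\[
\cH f=L_+f_1+iL_-f_2-i(\mathsf b\,\partial_y+\tfrac12\mathsf b_y)f+\mathsf Mf,\qquad L_\pm=\ell^a_\pm-\partial_y^2.
\]
Here $\mathsf b=\e^2\sigma_Yq$, and $\mathsf M$ is a real symmetric matrix acting on $(f_1,f_2)$. Both are $O(\e^2e^\tau\varrho)$, where $\varrho=\min(\langle x\rangle^2,\e^{-1/2})$. Applying $D$ or $\partial_y$ to them gains a factor $\e$.

We will differentiate several quadratic forms in $f(t)$, each of norm at most $C_K\kappa^{-2}$ on $H^1$. In doing so we substitute $\cD f=-i\cH f$. The omitted terms are at most $C_K\kappa^{-2}\norm f_{H^1}\norm{P_Uv}_{H^1}$, and we restore them at the end. With this convention, for real $\chi$,
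\begin{equation}\label{eq:multiplier}
\frac d{dt}\int\chi f_1f_2=\int(D\chi)f_1f_2+\ip{\chi f_2}{(\cH f)_2}-\ip{\chi f_1}{(\cH f)_1}.
\end{equation}

Step II: \emph{Norms.} Let $B=L_-+\e^2\kappa^2$ and $\zeta=\min(1,\e^2e^{a_0|x|})$. Define
\[
\norm\phi_B^2=\ip{B\phi}\phi,\qquad\norm\phi_\zeta^2=\int\zeta(|\nabla\phi|^2+|\phi|^2).
\]
Note that $\zeta\gtrsim\e^2\varrho$, and that $\zeta=1$ for $|x|\ge\e^{-1/4}$.

For real $\phi$, write $\phi=\beta(y)\varphi+\phi^\perp$ with $\beta=\frac12\int\phi\varphi_a\,dx$. The spectral gap of $\ell^a_-$ bounds the $L^2$ norms of $\phi^\perp$ and $\phi^\perp_x$ by $C\norm\phi_B$. The same bound holds for $\phi_y$, and hence for $\beta_y$. It follows that
\begin{equation}\label{eq:coercive}
\norm\phi_\zeta+\e\norm{\varrho\phi}_2\lesssim\norm\phi_B+\e\norm\phi_2\lesssim\kappa^{-1}\norm\phi_B.
\end{equation}
A function $\chi(\tau,Y)$ commutes with $\ell_-^a$, so
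\begin{equation}\label{eq:slowmult}
\norm{\chi\phi}_B\lesssim\kappa\norm\phi_B\qquad\text{if }\chi,\chi_Y=O(e^\tau).
\end{equation}

From now on $\beta$ is the coefficient of $f_2$, and $\psi=B^{-1}f_1$. Set
\begin{gather*}
\sT=\norm{f_2}_B^2,\qquad\sN=\e^2\norm\psi_B^2,\qquad\sZ=\e^2\norm{(1-\e^{-2}\partial_y^2)^{-1/2}\beta}_2^2,\\
\sE=\sT+\gamma^2\sN+\norm{f_1}_\zeta^2+\gamma^2\sZ.
\end{gather*}
By definition,
\begin{equation}\label{eq:dual}
\e|\ip{f_1}\phi|\le\sN^{1/2}\norm\phi_B,\qquad\text{and so}\qquad\e^2\norm{f_1}_2^2\lesssim\sN^{1/2}\norm{f_1}_\zeta.
\end{equation}
Interpolation in $y$ gives $\e^2\norm\beta_2^2\lesssim\sZ+(\sZ\sT)^{1/2}$. Together with \eqref{eq:coercive}, these bounds imply
\begin{equation}\label{eq:E}
\gamma\e^2\norm f_2^2+\norm f_\zeta^2\lesssim\sE.
\end{equation}
Finally, write $(\cH f)_2=Bf_2+\mathsf r$. Integrating by parts in the term containing $\mathsf b$, and using \eqref{eq:coercive} and \eqref{eq:E}, we get
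\begin{equation}\label{eq:r}
|\ip{\mathsf r}\phi|\lesssim\e\kappa\norm f_2\norm\phi_B\lesssim\kappa\gamma^{-1/2}\sE^{1/2}\norm\phi_B.
\end{equation}

Step III: \emph{The Energy.} Let $\sH=\ip{\cH f}f$. Differentiating along the flow of $X$,
\begin{align*}
\sH'={}&2\ip{\cH f}{Df}+\int\Big(\dv X|\nabla f|^2-2\sum_{i,j}\partial_iX^j\re(\partial_if\,\partial_j\bar f)\Big)\\
&+\int f_1^2\,(D+\dv X)(a^2-3\varphi^2)+\int f_2^2\,(D+\dv X)(a^2-\varphi^2)+O(\e e^\tau\norm f_\zeta^2).
\end{align*}
For $|x|\le\e^{-1/4}$ the field $X$ is nearly conformal. Indeed, $Dx=\e\sigma x$ there, and
\[
\partial_iX^j+\partial_jX^i=2\e\sigma\delta_{ij}+O(\e^3e^\tau\varrho),\qquad Da=-\e\sigma a+O(\e^3e^\tau\varrho).
\]
So the leading terms cancel in each of the three integrals, leaving coefficients which are $O(\e e^\tau\zeta)$. For $|x|\ge\e^{-1/4}$ this bound needs no cancellation, because $\zeta=1$. The function $\frac12\dv X-\e\sigma$ and its gradient obey the same bound. Hence
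\begin{equation}\label{eq:conformal}
\sH'=2\ip{\cH f}{\cD f}-2\e\ip{\cH f}{\sigma f}+O(\e e^\tau\norm f_\zeta^2).
\end{equation}
We have not yet used the equation, and \eqref{eq:conformal} also holds with $(L_-,\psi)$ in place of $(\cH,f)$.

Now let $\tilde\sH=\sH-2\e\int\sigma f_1f_2$. By \eqref{eq:multiplier} and \eqref{eq:conformal},
\[
\tilde\sH'=-4\e\ip{\sigma f_2}{Bf_2+\mathsf r}-2\e\int(D\sigma)f_1f_2+O(\e\kappa\sE).
\]
Here $D\sigma=\e(\sigma_\tau+2S_Y\sigma_Y)+O(\e e^\tau\zeta)$. Thus \eqref{eq:slowmult}--\eqref{eq:r} give
\begin{equation}\label{eq:energy}
|\tilde\sH'|\lesssim\e\kappa\sE,\qquad\gamma|\tilde\sH-\sH|\lesssim\kappa\sE.
\end{equation}

Step IV: \emph{Convexity.} For a function $\cG(t)$, write $[\cG]=(\e\kappa)^{-1}(\cG'+2\e\gamma\cG)$. Let $\mathsf p=\int f_1f_2$. By \eqref{eq:multiplier},
\[
\mathsf p'=2\sT+2\ip{\mathsf r}{f_2}-\sH.
\]
Differentiate $\sN=\e^2(2\ip{f_1}\psi-\ip{B\psi}\psi)$, using \eqref{eq:conformal} for $(L_-,\psi)$ and then \eqref{eq:coercive} and \eqref{eq:slowmult}. This gives
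\[
\sN'=2\e^2\mathsf p+2\e^2\ip{\mathsf r}\psi-\tfrac1{50}\e^5\kappa^2\norm\psi_2^2+O(\e\kappa\sN).
\]
Set $\cG_0=\tilde\sH+2\e\gamma\mathsf p+2\gamma^2\sN$ and $\omega=f_2+\e\gamma\psi$. Let $\sJ=\norm\omega_B^2=\sT+2\e\gamma\mathsf p+\gamma^2\sN$. The terms containing $\sH$ cancel in $[\cG_0]$, and \eqref{eq:energy} gives
\[
\kappa[\cG_0]=4\gamma\sJ+4\gamma\ip{\mathsf r}\omega+K\kappa(2\e\gamma\mathsf p+4\gamma^2\sN)-\tfrac1{25}\e^2\kappa^2\norm{\omega-f_2}_2^2+O(\kappa\sE).
\]
By \eqref{eq:r}, the second term is at least $-\gamma\sJ-C\kappa\sE$. By Cauchy--Schwarz, the third is at least $K\kappa(\gamma^2\sN-\sJ)$. The fourth is at least $-\frac2{25}\sJ-C\kappa\sE$. Since $\sT\le2\sJ+2\gamma^2\sN$, we conclude that
\begin{equation}\label{eq:G0}
[\cG_0]\ge\tfrac K3(\sT+\gamma^2\sN)-C\sE.
\end{equation}

Step V: \emph{The Remaining Parts of $\sE$.} Let $\cG_1=-\e\kappa\int\zeta f_1f_2$. Since $|\zeta'|\le a_0\zeta$ and $\zeta\varphi^2\lesssim\e^2$,
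\[
\ip{\zeta f_1}{L_+f_1}\ge c\norm{f_1}_\zeta^2-C\e^2\norm{f_1}_2^2,\qquad|\ip{\zeta f_2}{Bf_2}|\lesssim\sT^{1/2}\norm{f_2}_\zeta.
\]
All other terms in $[\cG_1]$ are $O(\e^{1/2}\norm f_\zeta^2)$. So \eqref{eq:multiplier} and \eqref{eq:dual} give
\begin{equation}\label{eq:G1}
[\cG_1]\ge c\norm{f_1}_\zeta^2-C(\sT+\sN)^{1/2}\sE^{1/2}-C\e^{1/2}\sE.
\end{equation}

Next take $\theta(y)$ with $\norm\theta_2^2+\e^{-2}\norm{\theta'}_2^2\le1$. Then
\[
2\ip{\beta_t}\theta=\ip{f_2}{\cD(\theta\varphi_a)}-\ip{(\cH f)_1}{\theta\varphi_a}.
\]
We have $\norm{\cD(\theta\varphi_a)}_2\lesssim\e e^\tau$, $L_+(\theta\varphi_a)=-2a\theta\varphi-\partial_y^2(\theta\varphi_a)$, and $\norm{a\theta\varphi}_B+\norm{\partial_y(\theta\varphi_a)}_2\lesssim\e$. The terms containing $\mathsf b$ and $\mathsf M$ are $O(\e^2e^\tau\norm f_2)$. Therefore $|\sZ'|\lesssim\e\sZ^{1/2}(\sT+\sN+\norm{f_1}_\zeta^2)^{1/2}$. As $\kappa\gamma$ is increasing, $\cG_2=\kappa\gamma\sZ$ satisfies
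\begin{equation}\label{eq:G2}
[\cG_2]\ge\gamma^2\sZ-C(\sT+\sN+\norm{f_1}_\zeta^2).
\end{equation}

Let $\cG=\cG_0+K_1\cG_1+K_2\cG_2$. Choose $K_2$, $K_1$, $K$, and $\e^{-1}$ large, in this order. Then \eqref{eq:G0}--\eqref{eq:G2} give $[\cG]\ge\sE\gtrsim\e^2\norm f_{H^1}^2$. Restoring the terms omitted in Step I,
\[
\cG'+2\e\gamma\cG\ge c\e^3\kappa\norm v_{H^1}^2-C_K\e^{-3}\kappa^{-5}\norm{P_Uv}_{H^1}^2.
\]
Multiply by $\exp(2\int_0^\tau\gamma\,d\tau)$, which is comparable to $e^{(2\lambda+0.1)\tau}$ for fixed $K$. The left side then integrates to zero in time, and the estimate follows.
\end{proof}

\subsection{Exact Solutions}
For an integer $d\ge5$, let $\cY_\lambda^d$ be the space of functions on $(-\infty,0)\times\Omega$ with norm
\[
\sum_{j=0}^d\norm{e^{-\lambda\tau}\partial_t^j\xi}_{L^2_tH^{2(d-j)-1}}.
\]
For $j<d$, this norm controls $e^{-\lambda\tau}\partial_t^j\xi$ in $L^\infty_tH^{2(d-j)-3}$. By the Leibniz rule, multiplication is bounded from $\cY^d_\lambda\times\cY^d_\lambda$ to $\cY^d_{2\lambda}$, uniformly in $\e$.

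\begin{lemma}\label{lem:inverse}
In the setting of Proposition \ref{prop:carleman}, for $\e$ small, $P_U$ has a linear right inverse $\cY^d_{\lambda+0.1}\to\cY^d_\lambda$ of norm at most $\e^{-C_d}$, where $C_d$ depends only on $d$.
\end{lemma}

\begin{proof}
We use the standard duality argument \cite{Ho63}. Given $F$, Proposition \ref{prop:carleman} bounds the functional $P_Uv\mapsto\int\ip Fv\,dt$. Extend it by zero on the orthogonal complement of its domain. This gives a linear right inverse $e^{(\lambda+0.1)\tau}L^2H^{-1}\to e^{\lambda\tau}L^2H^{-1}$ of norm $O(\e^{-3})$.

To gain regularity, let $J=(1+\e^4\partial_t)^d$. The inverse of $1+\e^4\partial_t$ is an average over past times, and has norm at most one on these spaces. The time derivatives of the coefficients of $P_U$ are $O(e^\tau)$. So $JP_UJ^{-1}-P_U$ has norm $O(\e^4)$ from $e^{\lambda\tau}L^2H^{-1}$ to $e^{(\lambda+0.1)\tau}L^2H^{-1}$. A Neumann series now solves $JP_UJ^{-1}\tilde\xi=JF$.

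The function $\xi=J^{-1}\tilde\xi$ solves $P_U\xi=F$ and has $d$ time derivatives in $e^{\lambda\tau}L^2H^{-1}$. The equation expresses $(1-\Delta)\xi$ through $\xi_t$, $\xi$ and $F$, which gives the spatial regularity by induction.
\end{proof}

We apply this lemma first on the cylinder and then on the plane. Fix a smooth $\Xi\ge0$ with $\Xi(p)=0$ for $p\le0$ and $\Xi(p)=p$ for $p\ge1$. For a large integer $N$ and a function $u$ on the cylinder, define the delayed function
\[
u^{(N)}(t,x,y)=u\big(t-\e^{-1}\Xi\big(N^{-1/2}(|Y|-2\pi N)\big),x,y\big),\qquad(x,y)\in\R^2.
\]
It agrees with $u$ for $|y|\le NL$. Below, $C_r$ and $O_r$ indicate constants independent of $L$ and $N$.

\begin{prop}\label{prop:ancient}
Let $0<r<1$ and $s\ge1$, and let $L$ be sufficiently large. There are solutions $\uper$ on the cylinder and, for all large $N$, $u_N$ on the plane, defined for $t\le0$, with the following properties.
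\begin{enumerate}
\item The derivatives of $\uper-Q$ of order at most two are $O(e^{0.8\tau})$ in $L^\infty_yL^2_x$. At $t=0$, $\uper$ has
\[
m=4P_r(\e y)+O_r(\e),\qquad m_t=-8\e P_r''(\e y)+O_r(\e^2).
\]
\item $u_N(t)-Q\in\Sigma$, and $\norm{u_N(t)-Q}_{H^s}\le C_Ne^{\tau/2}$.
\item $\norm{u_N(0)-\uper^{(N)}(0)}_{H^1}\to0$ as $N\to\infty$, and $\norm{u_N(0)-Q}_\Sigma^2\le C_rNL$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $d\ge s+5$, and then $M\ge C_d+2d+10$. Take $U$ from Lemma \ref{lem:wkb}, with $n$ to be chosen. The function $U+\xi$ is a solution if
\[
P_U\xi=-e^{iS/\e}\mathcal R-2U|\xi|^2-\bar U\xi^2-|\xi|^2\xi.
\]
The first term on the right is $O(\e^{n-1})$ in $\cY^{M+5}_{0.9}$. For $n$ large and $\e$ small, Lemma \ref{lem:inverse} and the contraction mapping theorem give a solution $\uper=U+\xi$ with $\norm\xi_{\cY^{M+5}_{0.8}}\le\e^{M+1}$. In particular,
\begin{equation}\label{eq:percorr}
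\norm{\partial^\alpha_{t,x,y}(\uper-U)(t)}_{L^\infty_yL^2_x}\le\e^Me^{0.8\tau}\qquad\text{for }|\alpha|\le M.
\end{equation}
This proves (1).

Now fix $\e$ and let $N\to\infty$. Once $N^{-1/2}\le\e^2$, the function $U^{(N)}$ is admissible on $\R^2$ with constants independent of $N$ and $\e$. By Lemma \ref{lem:inverse}, \eqref{eq:percorr} and a Neumann series, the linearization at $\uper^{(N)}$ has a right inverse $\cY^d_{0.6}\to\cY^d_{0.5}$ which is bounded uniformly in $N$.

The function $\uper^{(N)}$ fails to solve NLS only through terms in which $\partial_y$ falls on the delay. These terms are $O(N^{-1/2}e^{0.8\tau})$. They vanish for $|y|\le NL$ and decay exponentially in $N^{-1/2}(|y|-NL)$. Their norm in $\cY^d_{0.6}$ is therefore $O(N^{-1/4})$. A second contraction gives a solution $u_N$ with $u_N-\uper^{(N)}\to0$ in $\cY_{0.5}^d$. This proves the unweighted statements in (2) and (3).

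For the weight, let $\xi=u_N-U^{(N)}$, and let $F$ be the error made by $U^{(N)}$ in NLS. Since $\xi$ and $\langle x\rangle U^{(N)}$ are bounded, the mass identity for $\xi$ gives
\[
\frac d{dt}\norm{\min(|x|,j)\,\xi}_2\le C_r\norm\xi_{H^1}+\norm{xF}_2\le\e^2(NL)^{1/2}e^{\tau/2}
\]
for large $N$ and all $j$. Integrating from $-\infty$ and letting $j\to\infty$ gives $\norm{x\xi(t)}_2^2\le NL$. As $\norm{U^{(N)}(0)-Q}_\Sigma^2\le C_rNL$ for large $N$, the proof is complete.
\end{proof}

\section{Blow-Up}\label{sec:blowup}

\subsection{An Estimate on Thin Strips}
For $h>0$ let $\eta(y)=ch^{-1}(1-y^2/h^2)_+^4$, with $c$ chosen so that $\int\eta=1$. Set
\[
\cK(t,b)=\iint\eta(y-b)|u_y|^2.
\]
The next lemma bounds the potential energy in a strip using only the derivative across the strip. Its statement and proof adapt \cite[Lemma 2.1]{Li26}, where the region is the exterior of a ball.

\begin{lemma}\label{lem:strip}
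There are absolute constants $\mu_0$ and $C$ such that the following holds. If $u-Q\in C(I;H^1)$ is a solution on a compact interval $I$, and $\int_{|y-b|\le h}m\,dy\le\mu\le\mu_0$ on $I$, then
\[
h\int_I\iint\eta(y-b)|u|^4\le C\mu^2\Big(1+\frac{|I|}{h^2}\Big)+C\mu^{3/2}h^{-1/2}\int_I\cK(t,b)^{1/2}dt.
\]
\end{lemma}

\begin{proof}
After multiplying by $e^{it}$, translating and scaling, we may take $h=1$ and $b=0$. For $0<\theta<1$ let $W_I(\theta)=\int_I\iint_{|y|<1-\theta}|u|^4$. Let $\chi(y)$ be a cutoff equal to $1$ for $|y|<1-\theta$ and supported in $|y|<1-\theta/2$. Then
\[
F(t):=\norm{[\Delta,\chi]u}_2\lesssim\theta^{-3}\cK^{1/2}+\theta^{-2}\mu^{1/2}.
\]
On a subinterval $J$, the Strichartz estimate for $\chi u$ gives
\[
W_J(\theta)^{1/4}\lesssim\mu^{1/2}+W_J(\theta/2)^{3/4}+\int_JF.
\]
Divide $I$ into intervals on which $W_J(\theta/2)+\mu^{1/2}\int_JF\le\mu$, with equality on all but the last. On each of them $W_J(\theta)\lesssim\mu^2$. Summing,
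\[
W_I(\theta)\lesssim\mu^2+\mu W_I(\theta/2)+\mu^{3/2}\int_IF.
\]
Multiply by $\theta^3$, take the supremum in $\theta$, and absorb the middle term. The lemma follows because its left side is at most $C\int_0^1\theta^3W_I(\theta)\,d\theta$.
\end{proof}

\subsection{Cutting the Line}
We fix a large absolute constant $A$, as required in Lemma \ref{lem:cells}, and a small absolute constant $\mu\le\mu_0$, as required in Lemma \ref{lem:front}. We set $h=\mu/(10A)$. These choices determine the absolute constant $C_0\ge2$ of Lemma \ref{lem:tangent}. We put $T=L/C_0$.

\begin{prop}\label{prop:blowup}
Let $r$ be sufficiently close to $1$, and then let $L$ be sufficiently large. Suppose $w_{0,N}$ are Schwartz functions with $\norm{Q+w_{0,N}-u_N(0)}_\Sigma\to0$. Then for all large $N$, the solution with initial data $Q+w_{0,N}$ has $T^*\le T$.
\end{prop}

The proof occupies most of this section. Suppose that, along a subsequence, these solutions $u=Q+w$ exist on $[0,T]$. The symbol $o(\cdot)$ refers to $N\to\infty$. Unless stated otherwise, constants may depend on $r$ and $L$, but not on $N$.

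Put $R_0=(N+N^{2/3})L$. Proposition \ref{prop:ancient} gives
\begin{equation}\label{eq:data}
\norm{w(0)}_\Sigma^2\le C_rNL,\qquad\norm{w(0)}^2_{H^1(|y|>NL)}=o(N),\qquad\norm{w(0)}_{L^2(|y|>R_0)}=o(1).
\end{equation}
It also shows that on each strip $|y-y_0|\le2L$, the data $u(0)$ is within $o(1)$ in $H^1$ of $\uper(t_0)$ for some $t_0\le0$. This holds uniformly in $y_0$, with $t_0=0$ when $|y_0|\le(N-2)L$. Since $\uper$ converges to $Q$, it has the same mass and energy per period as $Q$.

Let $\mathsf k(y)=\frac1{2L}(\frac L2-|y|)_+^2$, so that $\mathsf k''=L^{-1}1_{[-L/2,L/2]}-\delta_0$. Define
\[
G(t,\cdot)=\mathsf k*\eta*\big(m(0)-4+tm_t(0)\big)+\Gamma(t,\cdot),\qquad\Gamma(t,\cdot)=-\int_0^t(t-t')\,\eta*\Pi(t')\,dt'.
\]
The function $\eta*(m(0)-4+tm_t(0))$ is bounded, and its mean over any interval of length $L$ is $o(1)$. Hence $G-\Gamma$ and its first derivatives are bounded, and $G-\Gamma$ also has mean $o(1)$ over such intervals. By \eqref{eq:virial}, uniformly on $[0,T]\times\R$,
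\begin{equation}\label{eq:G}
G_{bb}=4+o(1)-\eta*m,\qquad G_{tt}=-\eta*\Pi.
\end{equation}
Fix a number $\bar m=4+o(1)$ in $[4,5]$ such that $G_{bb}\le\bar m-\eta*m$.

Call $b$ \emph{light} at time $t$ if $\int_{|y-b|\le h}m(t,y)\,dy\le\mu$. If $b$ is light on $[t_1,t_2]$, then \eqref{eq:G}, Lemma \ref{lem:strip} and Young's inequality give
\begin{equation}\label{eq:light}
G_t(t_2,b)-G_t(t_1,b)\le C_1(1+t_2-t_1)-\int_{t_1}^{t_2}\cK(t,b)\,dt,
\end{equation}
where $C_1$ is absolute.

We find light points by minimization. A related use of the twice integrated slice mass appears in \cite{Ya26}. Let $I_j=[jL,(j+1)L]$, with midpoint $y_j$. Define
\begin{gather*}
H_j(t,b)=G(t,b)-\frac{\bar m}2\Big((b-y_j)^2-\frac{L^2}{12}\Big),\\
F_j^\pm(t,b)=H_j(t,b)+\frac A2\Big(b-y_j\mp\frac L8\Big)^2,\qquad g_j^\pm(t)=\min_{b\in\R}F_j^\pm(t,b).
\end{gather*}
The function $H_j$ is concave in $b$ and has the same mean over $I_j$ as $G$. For each $N$ the function $G$ is bounded, so the minimum is attained at some point $b_j^\pm(t)$, and $g_j^\pm$ is continuous. We omit the indices when they are fixed.

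\begin{lemma}\label{lem:tangent}
If $F(t,b)\le g(t)+h^2$, then $b$ is light at time $t$. Moreover, there is an absolute constant $C_0$ such that for all $t_0,t\in[0,T]$,
\begin{equation}\label{eq:tangent}
g(t)\le g(t_0)+(t-t_0)\,G_t(t_0,b(t_0))+C_0\big(|t-t_0|+|t-t_0|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $F_{bb}\le A-\eta*m$, the first hypothesis gives
\[
-2h^2\le F(t,b+3h)+F(t,b-3h)-2F(t,b)\le9Ah^2-h\int_{|y-b|\le h}m\,dy.
\]
So the mass is at most $10Ah=\mu$.

For \eqref{eq:tangent}, we treat $t>t_0$ and measure time from $t_0$. The other case is symmetric. Take $C_0\ge C_1$ with $C_1^2/C_0<h^2$, and suppose \eqref{eq:tangent} fails at $t_2>0$. Then for some $p>G_t(0,b(0))$, the function
\[
f(t)=g(t)-g(0)-pt-C_0t^2
\]
satisfies $f(t_2)>C_1t_2$. It is negative for small $t>0$, so it has a negative minimum over $[0,t_2]$ at an interior point $t_1$.

Define $\tilde f$ as $f$, with $g(t)$ replaced by $F(t,b(t_1))$. Then $\tilde f\ge f$, with equality at $t_1$, and so $\tilde f'(t_1)=0$. For $t\ge t_1$, as long as $\tilde f(t)\le f(t_1)+h^2$, we have $\tilde f-f\le h^2$ and $b(t_1)$ is light. During this time, \eqref{eq:light} gives
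\[
\tilde f'(t)\le C_1-C_0(t-t_1),\qquad\tilde f(t)\le f(t_1)+\frac{C_1^2}{2C_0}<f(t_1)+h^2.
\]
By continuity these bounds hold up to $t_2$. Hence $f(t_2)\le\tilde f(t_2)\le C_1t_2$, a contradiction.
\end{proof}

Taking $t_0=0$ in \eqref{eq:tangent} gives $g(t)\le g(0)+Ct$. Exchanging the two times then bounds $G_t$. Thus, uniformly in $j$ and $t$,
\begin{equation}\label{eq:upper}
g_j^\pm(t)\le C,\qquad G_t(t,b_j^\pm(t))\le C.
\end{equation}

\subsection{Two Bounds for the Integral of $G$}
Let $\mathcal S=L^\infty_tL^2_{x,y}\cap L^4_{t,x,y}$. Let $\delta\le h^{1/2}$ be a small constant, chosen in Lemma \ref{lem:front}. We measure the extent of the disturbance by
\[
\rho_\pm(t)=\inf\big\{R\ge R_0:\norm w_{\mathcal S([0,t]\times\{\pm y>R\})}\le\delta\big\},\qquad\rho=\max(\rho_+,\rho_-).
\]
These functions are finite and nondecreasing, and $\rho(0)=R_0$.

\begin{lemma}\label{lem:lower}
Suppose $R\in L\Z$ and $R\ge\rho(t)+1$. For large $N$,
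\[
\int_{-R}^RG(t,b)\,db\ge-C_rLR,\qquad\text{and}\qquad|G_b(t,b)|\le C\quad\text{for }|b|\ge R.
\]
\end{lemma}

\begin{proof}
Let $\chi=1-\eta*1_{[-R,R]}$. By \eqref{eq:virial},
\begin{equation}\label{eq:intG}
2\int_{-R}^R\Gamma\,db=V(t)-V(0)-tV_t(0)-8Et^2+2\int_0^t(t-t')\int\chi\Pi\,dy\,dt'.
\end{equation}
The parts of $V$, $V_t$, $E$ and $\int\chi\Pi$ which are linear in $\chi w$ are not controlled by $\mathcal S$, so we show that they cancel. They are, respectively,
\[
\alpha_1=2\iint\chi x^2Qw_1,\quad\alpha_2=-4\iint\chi(Q+2xQ')w_2,\quad\alpha_3=-\iint\chi Qw_1,\quad\alpha_4=-4\iint\chi Q^3w_1.
\]
By \eqref{eq:chain} and \eqref{eq:w}, we have $\alpha_1'=\alpha_2$, $\alpha_2'=16\alpha_3-2\alpha_4$ and $\alpha_3'=0$, up to errors. The errors come from $\chi''w$ and from $\chi(|w|^2+|w|^3)$, so they are $O(1)$ in $L^1(0,t)$ by the definition of $\rho$. Therefore
\[
\alpha_1(t)-\alpha_1(0)-t\alpha_2(0)-8\alpha_3(0)t^2+2\int_0^t(t-t')\alpha_4\,dt'=O(1).
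\]

We subtract this from \eqref{eq:intG} and bound what remains. First,
\begin{gather*}
V-\alpha_1=\iint x^2\big((1-\chi)(|u|^2-Q^2)+\chi|w|^2\big)\ge-2R\int x^2Q^2dx,\\
\int\chi\Pi\,dy-\alpha_4\ge-C-C\iint\chi(|w|^2+|w|^4).
\end{gather*}
The right side of the second inequality is $O(1)$ in $L^1(0,t)$. At time zero, \eqref{eq:data} gives $|V-\alpha_1|+|V_t-\alpha_2|\le C_rR$. Finally, again at time zero,
\[
E-\alpha_3=\iint\tfrac12|\nabla w|^2-\tfrac14(|u|^4-Q^4-4Q^3w_1)-(1-\chi)Qw_1=o(R).
\]
Indeed, each period in $|y|\le NL$ contributes $o(1)$, because $\uper$ has the energy of $Q$. The rest is $o(R)$ by \eqref{eq:data} and the uniform local $H^1$ bound on the data. Since $\int_{-R}^R(G-\Gamma)\,db=o(R)$ and $t\le L$, the first claim follows.

For $b\ge R$, let $\chi=\eta*1_{[b,\infty)}$ instead. Then
\[
\Gamma_b(t,b)=\int\chi\big(m(t)-m(0)-tm_t(0)\big)dy,\qquad\int\chi(m-4)\,dy=\iint\chi|w|^2-2\alpha_3.
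\]
As before $\alpha_3(t)-\alpha_3(0)=O(1)$, and $\int\chi m_t(0)\,dy=O(1)$ by \eqref{eq:virial}. The case $b\le-R$ is the same.
\end{proof}

In the next lemma, all sums are over the indices with $I_j\subset[-R,R]$.

\begin{lemma}\label{lem:cells}
Let $t$ and $R$ be as in Lemma \ref{lem:lower}. Suppose $g_j^\pm(t)\le\lambda_j$ and $|\lambda_{j+1}-\lambda_j|\le L^2$ for all $j$. Then
\begin{equation}\label{eq:cells}
\int_{-R}^RG(t,b)\,db\le L\sum\lambda_j+C.
\end{equation}
Furthermore,
\begin{equation}\label{eq:sum}
\sum\big(|g_j^\pm(t)|+|b_j^\pm(t)-y_j|^2\big)\le CR.
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar G_j$ be the mean of $G$ over $I_j$. Put $e_j=\bar G_j-\lambda_j$ and $\beta_j^\pm=b_j^\pm-y_j\mp L/8$.

Suppose first that $|\beta_j^\pm|\le L/8$ for both signs. Then $H_j\le\lambda_j$ at a point of $[y_j-L/4,y_j]$ and at a point of $[y_j,y_j+L/4]$. By concavity, either $H_j(y_j)\le\lambda_j$, or $H_j\le\lambda_j$ at both points $y_j\pm L/4$. Jensen's inequality, on $I_j$ or on its two halves, gives $e_j\le0$.

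In general, $H_j$ lies below its tangent at $b_j^\pm$, which has slope $-A\beta$ with $\beta=\beta_j^\pm$. Averaging over $I_i$ and writing $d=y_i-y_j$, we obtain
\begin{equation}\label{eq:parabola}
\bar G_i\le g_j^\pm+\tfrac12A\beta^2+\tfrac18A|\beta|L-A\beta d+\tfrac52d^2.
\end{equation}
If $|\beta|>L/8$, this gives $e_i\le\frac32A\beta^2-A\beta d+\frac52d^2+L|d|$. For $A\ge400$ it follows that
\begin{equation}\label{eq:well}
e_j\le\tfrac32A\beta^2,\qquad\text{and}\qquad e_i\le-\tfrac1{50}A^2\beta^2\quad\text{when }\tfrac1{20}\le\frac d{A\beta}\le\tfrac1{10}.
\end{equation}

We check that these cells $I_i$ lie in $[-R,R]$, taking $\beta>0$ for definiteness. If $b_j^\pm\le R$, the concavity of $H_j$ and the bound on $G_b(t,R)$ give $A\beta\le C+5(R-y_j)$. If $b_j^\pm>R$, the bound on $G_b$ gives $A\beta\le C$. So the cells lie in $[-R,R]$ except for a bounded number of $j$, and for those $j$ we have $|\beta|\le C$.

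For all other $j$, \eqref{eq:well} bounds $A|\beta|$ by an absolute multiple of the discrete Hardy--Littlewood maximal function, at $j$, of the sequence $(e_i)_-^{1/2}1_{|y_i|<R}$. By the maximal theorem on $\ell^2$,
\[
A^2\sum_{|\beta_j^\pm|>L/8}(\beta_j^\pm)^2\le C_2\sum(e_j)_-+C,
\]
with $C_2$ absolute and independent of $A$. We fix $A\ge\max(400,3C_2)$. Then $\sum(e_j)_+\le\frac12\sum(e_j)_-+C$, and so
\[
\sum e_j\le-\tfrac12\sum(e_j)_-+C.
\]
This proves \eqref{eq:cells}.

By \eqref{eq:upper} we may take $\lambda_j$ constant. Lemma \ref{lem:lower} then gives $\sum(e_j)_-\le CR$, and hence $\sum(\beta_j^\pm)^2\le CR$. The bound on $g_j^\pm$ follows from \eqref{eq:upper} and from \eqref{eq:parabola} with $i=j$.
\end{proof}

\subsection{The Extent of the Disturbance}

\begin{lemma}\label{lem:front}
If $\delta$ is sufficiently small, then $\rho(T/2)=NL+o(N)$.
\end{lemma}

\begin{proof}
Step I: \emph{Choice of a Time.} There is $t_*\ge T/2$ such that, with $\rho_*=\rho(t_*)$ and $t^*=t_*+\rho_*^{-1/10}$, we have $t^*\le T$ and $\rho(t^*)\le2\rho_*$. Otherwise $\rho$ would double infinitely often within a time $CR_0^{-1/10}$ after $T/2$, contradicting $\rho(T)<\infty$.

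We use only the cuts with sign $+$, and omit the sign. Take $R\in L\Z\cap[3\rho_*,4\rho_*]$ and set $\Lambda_j=\rho_*^{1/10}(1+|g_j(t^*)|)$. By \eqref{eq:sum}, for the cells in $[-R,R]$,
\begin{equation}\label{eq:Lambda}
\sum\Lambda_j\le C\rho_*^{11/10},\qquad|b_j(t)-y_j|\le C\rho_*^{1/2}\quad\text{for }t\le t^*.
\end{equation}
Apply \eqref{eq:tangent} from $t_2$ to $t^*$, and then from $t_2$ back to $t_1$. For $t_1\le t_2\le\frac12(t_*+t^*)$, this gives
\begin{equation}\label{eq:lip}
G_t(t_2,b_j(t_2))\ge-C\Lambda_j,\qquad g_j(t_2)\ge g_j(t_1)-C\Lambda_j(t_2-t_1).
\end{equation}

Let $D=\rho_*^{2/3}$. For $R_0\le y_*\le\rho_*$, let $\Lambda(y_*)$ be the smallest $\Lambda_j$ with $y_j-y_*\in[3D,4D]$. We claim that there is a constant $\theta>0$ such that, for $t_0\le t_*$,
\begin{equation}\label{eq:claim}
\rho_+(t_0)\le y_*\quad\text{implies}\quad\rho_+\big(t_0+\theta/\Lambda(y_*)\big)\le y_*+5D.
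\end{equation}

Step II: \emph{Improved Smallness up to Time $t_0$.} Let $J=\{j:y_j-y_*\in[D,2D]\}$ and $b_j=b_j(t_0)$. Since $\delta^2\le h$, every $b\ge y_*+h$ is light on $[0,t_0]$. By \eqref{eq:Lambda} this includes $b_j$ for $j\in J$. So \eqref{eq:light} and \eqref{eq:lip} give
\[
\int_0^{t_0}\cK(t,b_j)\,dt\le C\Lambda_j.
\]
The critical point equation for $b_j$ is
\[
G_b(t_0,b_j)+(A-\bar m)b_j=(A-\bar m)y_j+AL/8.
\]
Since $|G_{bb}|\le C$ at light points, $|b_i-b_j|\ge c|i-j|$ for $i,j\in J$. The strips $|y-b_j|\le h$ therefore have bounded overlap.

Let $\chi$ be the average of $\eta*1_{[b_j,\infty)}$ over $j\in J$. It vanishes for $y\le y_*$ and equals $1$ for $y\ge y_*+\frac52D$. As $w_y=u_y$,
\[
\int_0^{t_0}\norm{[\Delta,\chi]w}_2^2\,dt\le CD^{-2}\rho_*^{11/10}=o(1).
\]
Apply the Strichartz estimate to $\chi w$, using \eqref{eq:w}, and treat the linear terms by Gronwall's inequality. The data is $o(1)$ by \eqref{eq:data}, and the nonlinear terms are $O(\delta^2)$ because $\rho_+(t_0)\le y_*$. Thus
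\begin{equation}\label{eq:improved}
\norm w_{\mathcal S([0,t_0]\times\{y>y_*+\frac52D\})}\le C\delta^2+o(1).
\end{equation}

Step III: \emph{A Barrier After Time $t_0$.} Let $j$ attain $\Lambda(y_*)$. Put $b=b_j(t_0)$ and $\ell=\theta/\Lambda_j$, with $\theta\le\frac14$. On $[t_0,t_0+2\ell]$ we have $g_j\ge g_j(t_0)-C\theta$ by \eqref{eq:lip}. As long as $b$ remains light, \eqref{eq:light} and \eqref{eq:upper} give
\[
F_j(t,b)\le g_j(t_0)+C\ell-\int_{t_0}^t(t-t')\cK(t',b)\,dt'.
\]
Hence $F_j(t,b)-g_j(t)\le C\theta<h^2$ for small $\theta$. By Lemma \ref{lem:tangent} and continuity, $b$ is light on the whole interval. Taking $t=t_0+2\ell$ and writing $I=[t_0,t_0+\ell]$, we find
\[
\Big(\int_I\cK(t,b)^{1/2}dt\Big)^2\le\ell\int_I\cK(t,b)\,dt\le C\theta.
\]
For small $\theta$, Lemma \ref{lem:strip} now bounds $\norm w_{L^4(I\times\{|y-b|\le h/2\})}^2$ by an absolute multiple of $\mu$.

Let $\chi(y)$ increase smoothly from $0$ to $1$ across $|y-b|\le h/2$. Let $\mathsf X$ be the $\mathcal S$ norm of $\chi w$ on $[t_0,t]\subset I$. The terms of \eqref{eq:w} without derivatives are $O(|w|+|w|^3)$. So the Strichartz estimate and \eqref{eq:improved} give
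\[
\mathsf X\le C(\delta^2+\theta^{1/2})+o(1)+C_3(\ell+\mu+\mathsf X^2)\mathsf X,
\]
with $C_3$ absolute. We fix $\mu$ so that $C_3\mu\le\frac14$. By continuity, $\mathsf X\le C(\delta^2+\theta^{1/2})+o(1)$ on $I$. Choose $\delta$ and then $\theta$ small, so that the sum of this bound and \eqref{eq:improved} is at most $\delta$. This proves \eqref{eq:claim}.

Step IV: \emph{Iteration.} Let $z_i=R_0+5iD$, and suppose $z_n<\rho_+(t_*)$. Start from $t_0=0$ and apply \eqref{eq:claim} with $y_*=z_0,\dots,z_{n-1}$ in turn. Since $\rho_+$ is nondecreasing, every time reached is less than $t_*$. Thus $\sum_{i<n}\Lambda(z_i)^{-1}\le T/\theta$.

On the other hand, $\sum_{i<n}\Lambda(z_i)\le C\rho_*^{11/10}/D$ by \eqref{eq:Lambda}. Cauchy--Schwarz gives $n^2\le C\rho_*^{11/10}/D$, and so
\[
\rho_+(t_*)\le R_0+C(\rho_*^{11/10}D)^{1/2}=R_0+C\rho_*^{53/60}.
\]
The same argument applies to $\rho_-$. Hence $\rho(T/2)\le\rho_*=R_0+o(N)$.
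\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Proposition \ref{prop:blowup}]
Consider a cell $I_j$ with $|y_j|\le(N-2)L$. By Proposition \ref{prop:ancient}(1), and since $\int\mathsf k=L^2/24$, on this cell
\[
G(0,\cdot)=4\,\mathsf k*P_r(\e\,\cdot)-\frac{L^2}6+O_r(L),\qquad G_t(0,b)=\frac{4L}\pi\big(P_r(\e b)-1\big)+O_r(1).
\]
As $r\to1$, the function $4\,\mathsf k*P_r(\e\,\cdot)$ tends to $2(b-y_j)^2$ on $I_j$, with an error which is uniformly small relative to $L^2$. Also $P_r(\e b)\to0$ uniformly for $|b-y_j|\le L/4$. So we can fix $r$, and then take $L$ and $N$ large, so that
\[
H_j(0,b)\le\frac{L^2}{16C_0}\quad\text{and}\quad G_t(0,b)\le-L\qquad\text{for }|b-y_j|\le\frac L4.
\]
In particular $g_j^\pm(0)\le L^2/(16C_0)$.

Since $m\ge0$, we have $G(0,\cdot)\ge-L^2/6$ everywhere. Hence $H_j(0,b)\ge-\frac52(b-y_j)^2$, and as $A\ge400$ this forces $|b_j^\pm(0)-y_j|\le L/4$. Now \eqref{eq:tangent} at $t=T/2=L/(2C_0)$ gives, for large $L$,
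\[
g_j^\pm(T/2)\le\frac{L^2}{16C_0}-\frac{L^2}{2C_0}+\frac L2+\frac{L^2}{4C_0}\le-\frac{L^2}{8C_0}.
\]

Take $\lambda_j=-L^2/(8C_0)$ for $|y_j|\le(N-N^{1/2})L$. Beyond this range, let $\lambda_j$ increase with $|y_j|$ in steps of $L^2$ until it exceeds the bound in \eqref{eq:upper}, and then keep it constant. For large $N$, the hypotheses of Lemma \ref{lem:cells} hold at $t=T/2$. By Lemma \ref{lem:front} we may take $R=NL+o(N)$. Lemmas \ref{lem:lower} and \ref{lem:cells} yield
\[
-C_rNL^2-o(N)\le\int_{-R}^RG(T/2,b)\,db\le-\frac{NL^3}{4C_0}+o(N).
\]
This is impossible if $L>4C_0C_r$ and $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Choose $r$ and $L$ as in Propositions \ref{prop:ancient} and \ref{prop:blowup}. We claim that for large $N$, all data at distance less than $1/N$ from $u_N(0)$ in $\Sigma$ have $T^*\le T$. Otherwise, for infinitely many $N$ some such data has $T^*>T$. By density and lower semicontinuity of the lifespan, its difference from $Q$ may be taken to be Schwartz. This contradicts Proposition \ref{prop:blowup}.

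Fix such an $N$ and let $u=u_N$, extended to its maximal interval. It converges to $Q$ in negative time by Proposition \ref{prop:ancient}(2), and $T^*\le T$. Continuous dependence in $\Sigma$ on $[t_0,0]$ gives the last statement of the theorem.

For the corollary, choose $t_0$ with $\norm{u(t_0)-Q}_{H^s}<\delta$, and approximate $u(t_0)-Q$ in $H^s\cap\Sigma$ by an element of $C_c^\infty(\R^2)$.
\end{proof}

\end{document}
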